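\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Cyl}{\mathcal{C}}
\newcommand{\Av}{\mathcal{A}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\tx}{\tilde\xi}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\hcap}{hcap}

\title{Values of Brownian intersection exponents:\\ A proof without SLE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper gives an elementary proof of the formulas of Lawler, Schramm and
Werner for the Brownian intersection exponents $\tx(w_1,\dots,w_k)$ in the
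half-plane, for all $w_j\ge0$, and $\xi(w_1,\dots,w_k)$ in the plane, when in
addition $w_1,w_2\ge1$. The proof uses no SLE process and no previously
computed exponent. We first show that a moment of the Poisson kernel in the
complement of one Brownian excursion has a mean value property. The maximum
principle turns this into a functional equation for $\tx(1,w)$, and concavity
then determines all the half-plane exponents. The same mean value property in
a cylinder gives the plane exponents.
\end{abstract}

\section{Introduction}

Consider $k$ packs of independent planar Brownian motions, containing
$n_1,\dots,n_k$ paths started from distinct points. The probability that
different packs are disjoint up to time $t$ is $t^{-\xi/2+o(1)}$. If the paths
must also stay in a half-plane, it is $t^{-\tx/2+o(1)}$. This defines the
intersection exponents $\xi(n_1,\dots,n_k)$ and $\tx(n_1,\dots,n_k)$.

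Lawler and Werner \cite{LW1} extended $\tx$ to a symmetric function of
nonnegative real arguments. Arguments equal to $0$ may be deleted, $\tx(w)=w$,
and the cascade relations
\begin{equation}\label{cascade}
\tx(w_1,\dots,w_k)=\tx\bigl(w_1,\dots,w_j,\tx(w_{j+1},\dots,w_k)\bigr),
\qquad 1\le j<k,
\end{equation}
hold. They also extended $\xi$, and showed that there is a function $\eta$ with
\begin{equation}\label{xieta}
\xi(w_1,\dots,w_k)=\eta\bigl(\tx(w_1,\dots,w_k)\bigr)
\qquad\text{whenever } w_1,w_2\ge1 .
\end{equation}
We give a new proof of the two main theorems of Lawler, Schramm and Werner in
\cite{LSW3}.

\begin{theorem}\label{half}
For all $k\ge2$ and $w_1,\dots,w_k\ge0$,
$$
\tx(w_1,\dots,w_k)=
\frac{\bigl(\sqrt{24w_1+1}+\dots+\sqrt{24w_k+1}-(k-1)\bigr)^2-1}{24}.
$$
\end{theorem}

\begin{theorem}\label{plane}
For all $x\ge10/3$, $\eta(x)=\bigl((\sqrt{24x+1}-1)^2-4\bigr)/48$. Hence, for
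all $k\ge2$, $w_1,w_2\ge1$ and $w_3,\dots,w_k\ge0$,
$$
\xi(w_1,\dots,w_k)=
\frac{\bigl(\sqrt{24w_1+1}+\dots+\sqrt{24w_k+1}-k\bigr)^2-4}{48}.
$$
\end{theorem}

It is convenient to set, for $p\ge0$,
$$
\Lambda(p):=p(2p+1)/3,\qquad\text{so that}\qquad
\Lambda(p+q)=\Lambda(p)+\Lambda(q)+\tfrac43pq .
$$
Since $24\Lambda(p)+1=(4p+1)^2$, the theorems say that
\begin{equation}\label{goal}
\tx\bigl(\Lambda(p_1),\dots,\Lambda(p_k)\bigr)=\Lambda(p_1+\dots+p_k),
\qquad
\eta(\Lambda(q))=\frac{q^2}3-\frac1{12}\quad(q\ge2).
\end{equation}

The original proof \cite{LSW1,LSW2,LSW3} establishes the locality of $SLE_6$
and the equivalence of its chordal and radial versions. It computes one-sided,
radial and two-sided exponents for this process, and transfers them to Brownian
motion by the universality argument of \cite{LW2}. Shorter routes were found
later. In the half-plane, Werner \cite{W2} obtains $\tx(5/8,\cdot)$ from the
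restriction property of $SLE_{8/3}$ \cite{LSWr} and Girsanov's theorem, and
observes that the other exponents can be recovered from this function and the
results of \cite{LW1}; see also the survey \cite{Wu}. In the plane, one can
identify the Brownian hull with an $SLE_6$ hull \cite{W1,LSWr} and then use the
radial computation of \cite{LSW2}. Each of these routes constructs a second
random object, proves a locality or restriction theorem for it, computes its
exponents, and identifies them with the Brownian ones.

Here we work with the Brownian path directly. In Section~\ref{smean}, a Taylor
expansion for a \emph{fixed} path shows that a certain Brownian expectation has
a mean value property. This one computation serves for both theorems. In
Section~\ref{sone}, comparison with monomials shows that $\tx(1,\cdot)$
commutes with the map $\Lambda(p)\mapsto\Lambda(p+3/4)$. In
Section~\ref{sconc}, we observe that a concave function commuting with such a
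shift is itself a shift. Two applications of this fact give
Theorem~\ref{half}, with no two-sided computation. Section~\ref{splane} treats
the plane. The only facts about the exponents that we quote are
\eqref{cascade}, \eqref{xieta} and their standard description in terms of
excursions. These facts do not involve SLE, and are also inputs to
\cite{LSW3}.

Several ideas are borrowed. The functional $\Psi$ below is the one that gives
the $SLE(8/3,\rho)$ restriction martingale in \cite[Section~8]{LSWr}, and the
cancellation in our Taylor expansion is the one found there. Friedrich and
Werner \cite{FW} derived differential identities from restriction by removing a
small boundary set, and related $SLE_{8/3}$ to the level-two equations of
\cite{BPZ}; our mean value property is a weak form of such an equation. The
vector field used in the cylinder is that of the annulus Loewner equation (see
\cite{Z}). Commutation relations between exponents are central to
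\cite{LW2,LSW1}, and the maximum principle is used with explicit eigenfunctions
in \cite{LSW2,LSW3}. Lemma~\ref{rigid} is a uniqueness statement of
Bohr--Mollerup type, of a kind familiar in iteration theory \cite{KS}.

\section{Notations and terminology}

Let $\HH$ be the upper half-plane and let $\Cyl_T$ be the cylinder
$\{0<\im\zeta<T\}/2\pi\Z$. The letters $c,C$ denote positive constants that may
change from line to line, and $f\asymp g$ means $cg\le f\le Cg$.

For points $u\ne v$ on analytic boundary arcs of a domain $D$, let $\mu_D(u,v)$
be the measure on Brownian excursions from $u$ to $v$ in $D$. Its mass is the
boundary Poisson kernel $H_D(u,v)$, normalized by $H_\HH(u,v)=(v-u)^{-2}$.
Restricting $\mu_D(u,v)$ to the paths that stay in a subdomain $D'$ gives
$\mu_{D'}(u,v)$, and a conformal map $g$ carries $\mu_D(u,v)$ to
$|g'(u)g'(v)|\,\mu_{g(D)}(g(u),g(v))$; see \cite{LW2} and
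\cite[Chapter~5]{L}. Integrating $u$ and $v$ over two boundary arcs gives the
conformally invariant \emph{crossing measure} $\mu$ between them. If $D$ is
simply connected and the $\pi$-extremal distance $L$ between the arcs ($\pi$
times their extremal distance) is at least $1$, the mass of $\mu$ is
\begin{equation}\label{mass}
\iint H_D(u,v)\,|du|\,|dv|\asymp e^{-L}.
\end{equation}

The exponents can equivalently be defined as follows \cite{LW1,LW2} (see also
\cite[Section~5]{LSW2} and \cite{LSWup}). For a left-right crossing $B$ of the
rectangle $(0,T)\times(0,\pi)$, let $L_-$ and $L_+$ be the $\pi$-extremal
distances between the vertical sides below and above $B$. For a crossing $B$ of
$\Cyl_T$, let $L\in[T/2,\infty]$ be the $\pi$-extremal distance between the
boundary circles in $\Cyl_T\setminus B$. Then, as $T\to\infty$,
\begin{align}
\int e^{-w'L_--wL_+}\,d\mu&=e^{-\tx(w',1,w)T+o(T)}&&(w,w'\ge0),\label{rect}\\
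\int e^{-wL}\,d\mu&=e^{-\xi(1,w)T+o(T)}&&(w>0).\label{cyl}
\end{align}
We will twice use H\"older's inequality in the form
\begin{equation}\label{holder}
\int X^nM^{h-n}\ \ge\ \Bigl(\int X^h\Bigr)^{n/h}\Bigl(\int M^h\Bigr)^{1-n/h},
\qquad n>h>0 .
\end{equation}

An \emph{$\HH$-excursion}, started anywhere in $\overline\HH$, is a Brownian
motion conditioned to stay in $\HH$. Its coordinates are a linear Brownian
motion and an independent three-dimensional Bessel process.

\begin{lemma}\label{meet}
There is a $\gamma\in(0,1)$ such that two independent $\HH$-excursions, started
in $\{|\zeta|\le\rho\}$ and stopped on $\{|\zeta|=R\}$, are disjoint with
probability at most $C(\rho/R)^\gamma$.
\end{lemma}

\begin{proof}
Start the paths anywhere on the unit semicircle. With probability bounded below,
and before reaching radius $4$, both visit $\{|\zeta-2i|<1/2\}$ and the first
closes a loop around this disk. Then they intersect. Now use scaling and the
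strong Markov property at the radii $4^j\rho$.
\end{proof}

The lemma also applies to a normalized excursion aimed at a boundary point
outside $\{|\zeta|<2R\}$, in a domain that agrees with $\HH$ in this disk.
Indeed, such a path is an $h$-process with $h(\zeta)$ comparable to a multiple
of $\im\zeta$ on $\{|\zeta|\le R\}$, so its stopped law has a bounded density
with respect to that of an $\HH$-excursion.

\section{A mean value property}\label{smean}

Fix $p>0$, and set
$$
\lambda:=\Lambda(p),\qquad w:=\Lambda(p+3/4)=\lambda+p+5/8 .
$$
A \emph{configuration} $\omega=(a,b,x,z)$ consists of real numbers $a<b<x$ and
a fourth boundary point $z$ of a domain $D$. It comes with a measure
$\mu_\omega$ on paths $B$ started at $a$. We treat two cases together.
\begin{itemize}
\item[(H)] $D=\HH$, $z>x$, and $\mu_\omega$ is the law of an $\HH$-excursion
from $a$.
\item[(C)] $D=\Cyl_T$ with $T=\im z>4$, $x<a+2\pi$, and
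$\mu_\omega=\int\mu_D(a,v)\,|dv|$, where $v$ runs over the top circle. This is
$\pi/T$ times the law of an $\HH$-excursion from $a$, stopped at height $T$ and
taken modulo $2\pi$.
\end{itemize}
Let $K(u):=H_{D\setminus B}(u,z)\le H_D(u,z)$, and define
$$
\Psi_\omega(B):=K(b)^\lambda\,K(x)^{5/8}\Bigl(\int_b^xK(u)\,du\Bigr)^p,
\qquad
F(\omega):=\int\Psi_\omega\,d\mu_\omega .
$$
If $B$ separates $x$ from $z$, then $K=0$. Otherwise, let $O$ be the component
of $D\setminus B$ adjacent to $[b,x]$ and $z$. It is simply connected, and
$K=\phi'$ on $[b,x]$, where $\phi:O\to\HH$ is conformal and
$|\phi(\zeta)|\sim1/|\zeta-z|$ near $z$.

We now perturb $D$ at $x$. Set $V(\zeta):=1/\zeta$ in case (H), and
\begin{equation}\label{V}
V(\zeta):=\frac12\cot\frac\zeta2+2\sum_{n\ge1}\frac{\sin n\zeta}{e^{2nT}-1}
\end{equation}
in case (C). In both cases, $V$ is real on $\R$ and
$V(\zeta)=1/\zeta+\beta\zeta+O(\zeta^3)$ for a real $\beta$. In case (C), the
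expansion $\frac12\cot\frac\zeta2=-\frac i2-i\sum_{n\ge1}e^{in\zeta}$ shows that
$\im V=-1/2$ on the top circle. For small $r>0$, let
$$
g(\zeta):=\zeta+r^2V(\zeta-x),\qquad
\omega^\pm:=\bigl(g(a),\,g(b),\,x\pm2r/\sqrt3,\,g(z)\bigr).
$$
We have $\im g(\zeta)=\bigl(1-r^2|\zeta-x|^{-2}+O(r^2)\bigr)\im\zeta$. So
$J:=\{\zeta\in D:\im g(\zeta)\le0\}$ lies between two half-disks about $x$ of
radii $r\pm O(r^3)$. By the argument principle, $g$ maps $D\setminus J$
conformally onto $\HH$, respectively $\Cyl_{T-r^2/2}$. Therefore
\begin{equation}\label{cov}
g\text{ carries the restriction of }\mu_\omega\text{ to }
\{B\cap J=\emptyset\}\text{ onto }g'(a)\,\mu_{\omega^\pm}.
\end{equation}
For a function $G$ of configurations, define
$$
\Av_rG(\omega):=e^{5\beta r^2/8}\,g'(a)\,g'(b)^\lambda\,|g'(z)|^w\;
\frac{G(\omega^+)+G(\omega^-)}2 .
$$

\begin{theorem}\label{mean}
As $r\to0$, $\Av_rF=F+o(r^2)$, uniformly on compact sets of configurations.
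\end{theorem}

\begin{proof}
All estimates below are locally uniform in $\omega$. Choose $d_0<1$ such that
$a,b,z$ are at distance more than $2d_0$ from $x$ in $D$, and let
$d:=\min\{d_0,\dist(x,B)\}$.

\emph{Paths that come close to $x$.} Taking $r=2\rho$ in \eqref{cov} and
comparing total masses gives $\mu_\omega(d\le\rho)=O(\rho^2)$. The ratio
$K(x)/H_D(x,z)$ is the probability that an independent excursion from $x$ to $z$
avoids $B$. Stop $B$ when it first comes within distance $\rho$ of $x$ and apply
Lemma~\ref{meet}: the conditional mean of $K(x)$ given $d\le\rho$ is
$O(\rho^\gamma)$. Since $\Psi_\omega\le CK(x)^{5/8}$, Jensen's inequality gives
\begin{equation}\label{near}
\int_{\{d\le\rho\}}\Psi_\omega\,d\mu_\omega=O(\rho^{2+5\gamma/8}).
\end{equation}

\emph{A fixed path that stays away from $x$.} Let $N$ be a large constant. We
claim that for every path with $d\ge Nr$,
\begin{equation}\label{fixed}
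g'(b)^\lambda|g'(z)|^w\,
\frac{\Psi_{\omega^+}(g(B))+\Psi_{\omega^-}(g(B))}2
=\Bigl(1-\tfrac58\beta r^2+O(r^3/d^3)\Bigr)\Psi_\omega(B).
\end{equation}
If $K=0$, both sides vanish. Otherwise, let $\chi:\HH\setminus\phi(J)\to\HH$ be
conformal with $\chi(u)=u+o(1)$ at infinity, and let
$\psi:=\chi\circ\phi\circ g^{-1}$. The normalized map associated with $g(B)$ is
$\psi/|g'(z)|$. Thus both sides of \eqref{fixed} are homogeneous of degree $w$
in $\phi$, and we may assume that $x=0$ and
$\phi(\zeta)=\zeta+c_2\zeta^2+c_3\zeta^3+\cdots$. With $\Delta:=-\phi(b)$, we
have to average
$$
R_t:=\chi'(-\Delta)^\lambda\,\psi'(t)^{5/8}
\Bigl(\frac{\psi(t)-\chi(-\Delta)}\Delta\Bigr)^p
$$
over $t=\pm2r/\sqrt3$.

By reflection, $\phi$ is univalent in $\{|\zeta|<d\}$. Koebe's theorems give
$c_2=O(1/d)$, $c_3=O(1/d^2)$ and $\Delta\ge d/4$, and show that $\phi(J)$ lies
between half-disks of radii $r\pm O(r^2/d)$. Recall \cite[Section~3.4]{L} that
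the normalized map of a hull $E\subset\{|u|\le\rho\}$ is
$u+\hcap(E)/u+O(\rho^3/|u|^2)$ for $|u|\ge2\rho$, where $\hcap$ is monotone and
equals $\rho^2$ for the half-disk. Hence
$$
\chi(u)=u+r^2/u+O(r^3/d^2),\qquad |u|\ge d/8 .
$$
On the circle $|\zeta|=d/2$ we have $|\phi|\ge2d/9$ and
$g^{-1}(\zeta)=\zeta-r^2V(\zeta)+O(r^4/d^3)$, so
$$
\psi=\phi+r^2\bigl(1/\phi-V\phi'\bigr)+O(r^3/d^2).
$$
This estimate extends inside the circle by the maximum principle, because
$\psi$ is analytic there by reflection, and so is
$$
1/\phi-V\phi'=-3c_2+(c_2^2-4c_3-\beta)\zeta+\cdots .
$$
Using Cauchy's estimates and $t^2=4r^2/3$, we get
$$
\psi(t)=t-\tfrac53c_2r^2+O(r^3/d^2),\qquad
\psi'(t)=1+2c_2t+(c_2^2-\beta)r^2+O(r^3/d^3).
$$
Consequently, up to $O(r^3/d^3)$,
$$
\log R_t=-\frac{\lambda r^2}{\Delta^2}
+\frac58\Bigl(2c_2t-\frac53c_2^2r^2-\beta r^2\Bigr)
+p\Bigl(\frac t\Delta+\frac{r^2}{3\Delta^2}-\frac{5c_2r^2}{3\Delta}\Bigr).
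$$
Since $\lambda-p/3=2p^2/3$, the right side equals
$tZ-\frac12t^2Z^2-\frac58\beta r^2$, where $Z:=\frac54c_2+p/\Delta$. So
$R_t=1+tZ-\frac58\beta r^2+O(r^3/d^3)$, and averaging gives \eqref{fixed}.

\emph{Integration.} Integrate \eqref{fixed} over $\{d\ge Nr\}$ and use
\eqref{cov}. Summing \eqref{near} over dyadic values of $\rho$ shows that the
error term contributes $O(r^{2+5\gamma/8})$. The paths that are missing from
$F(\omega)$ and $F(\omega^\pm)$ come within distance $O(r)$ of $x$. By
\eqref{near} for $\omega$ and $\omega^\pm$, they also contribute
$O(r^{2+5\gamma/8})$.
\end{proof}

For smooth $G$, Taylor's formula gives $\Av_rG=G+r^2\LL G+o(r^2)$, where
\begin{equation}\label{L}
\LL:=\frac23\partial_x^2+\frac58\beta
+\sum_{u\in\{a,b,z\}}\Bigl(V(u-x)\,\partial_u+h_u\re V'(u-x)\Bigr)
\end{equation}
and $(h_a,h_b,h_z)=(1,\lambda,w)$. In case (C), $V(z-x)\partial_z$ means the
derivative along the vector $V(z-x)$. It acts as $-\frac12\partial_T$ on
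functions that depend on $z$ only through $T$.

The function $F$ is invariant under real translations. In case (H), it is also
homogeneous of degree $-(\lambda+5/8+w)$. From now on, we normalize
configurations by $a=0$, and by $z=1$ in case (H). A function of normalized
configurations, such as the constant $1$, is always extended so as to have the
same invariance and homogeneity as $F$. We say that it \emph{vanishes at
infinity} on a set $X$ if, for each $\eps>0$, its absolute value is below $\eps$
outside a compact subset of $X$.

\begin{lemma}\label{compare}
Let $X$ be a closed set of normalized configurations on which $\LL1<0$, and let
$Y\subset X$ be such that the closure of $X\setminus Y$ is interior to $X$. Let
$G$ be smooth, $\sigma\in\{1,-1\}$ and $U:=\sigma(F-G)$. Suppose that
$\sigma\LL G<0$ on $X$, that $U\le0$ on $Y$, and that $\max\{U,0\}$ vanishes at
infinity on $X$. Then $U\le0$ on $X$.
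\end{lemma}

\begin{proof}
Since $F$ is locally bounded, $m:=\sup_XU$ is finite. Suppose that $m>0$. Then
$X\cap\{U>m/2\}$ has compact closure in the interior of $X$. On this set, for a
fixed small $r$, we have $\omega^\pm\in X$ and $\Av_r1\le1$, and
Theorem~\ref{mean} gives $U\le\Av_rU-cr^2\le m-cr^2$. This contradicts the
definition of $m$.
\end{proof}

\section{One-sided exponents}\label{sone}

Let $S(h):=\tx(1,h)$ and $\alpha(h):=S(h)-1-h$. For
$\Phi:(0,\infty)\to(0,\infty)$, write $\Phi^*:=\Lambda^{-1}\circ\Phi\circ\Lambda$.

\begin{theorem}\label{commute}
For all $p>0$, $S^*(p+3/4)=S^*(p)+3/4$.
\end{theorem}

We work in case (H), so that $F=F(b,x)$ with $0<b<x<1$. For $0<u<v$ and $h>0$,
set
$$
Q(u,v):=H_{\HH\setminus B}(u,v)/H_\HH(u,v),\qquad
f_h(\delta):=\E\bigl[Q(\delta,1)^h\bigr].
$$
Thus $Q(u,v)$ is the probability that an excursion from $u$ to $v$ avoids $B$.
It is conformally invariant, and $K(u)=Q(u,1)/(1-u)^2$.

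\begin{lemma}\label{hest}
\begin{enumerate}
\item[(i)] $Q(u,v)$ is increasing in $u$ and decreasing in $v$.
\item[(ii)] $f_h(\delta)=\delta^{\alpha(h)+o(1)}$ as $\delta\to0$, and
$\alpha(h)>0$.
\item[(iii)] If $s>\alpha(\lambda)$ and $\eps>0$, then
$F(b,x)\ge c\,b^s(x-b)^p$ whenever $x\ge\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Send $v$ to infinity by a M\"obius map. Then $B$ is bounded, with both
endpoints to the left of $u$, and $Q=\varphi'(u)$, where $\varphi$ maps the
unbounded component of $\HH\setminus B$ onto $\HH$ with
$\varphi(\zeta)\sim\zeta$. The Nevanlinna representation gives
$(\varphi^{-1})'(y)=1+\int(y-t)^{-2}\,dm(t)$, with $m\ge0$ supported to the left
of $\varphi(u)$. This decreases in $y$, so $\varphi'$ increases. The statement
for $v$ is symmetric.

(ii) By \eqref{mass}, $\HH$ with the arcs $[0,\delta]$ and $[1,\infty)$ is
conformally a rectangle with $e^{-T}\asymp\delta$. Consider a crossing from
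$u_0$ to $v_0$. Define $Q$ for this path, and let $L_+$ refer to the side
containing $[\delta,1]$. Then
$$
e^{-L_+}\asymp\int_{u_0}^\delta\int_1^{v_0}\frac{Q(u,v)}{(v-u)^2}\,dv\,du,
\qquad
\E\bigl[Q(u,v)^h\bigm|u_0,v_0\bigr]
=f_h\Bigl(\frac{(u-u_0)(v_0-v)}{(v-u_0)(v_0-u)}\Bigr).
$$
By (i), $e^{-L_+}\le C\delta\,Q(\delta,1)$, and the corresponding cross-ratio is
at most $\delta$. The set $\{u_0\le\delta/3,\ v_0\ge3\}$ has mass at least
$c\delta$. On it, $e^{-L_+}\ge c\delta\,Q(2\delta/3,2)$, and the corresponding
cross-ratio is at least $\delta/18$. Hence
$$
c\,\delta^{1+h}f_h(\delta/18)\le\int e^{-hL_+}\,d\mu\le C\delta^{1+h}f_h(\delta),
$$
and \eqref{rect} gives the first claim. Lemma~\ref{meet} gives
$f_1(\delta)\le C\delta^\gamma$, so $\alpha(h)\ge\gamma\min\{h,1\}$.

(iii) Let $\bar K$ be the mean of $K$ on $[b,x]$. By (i),
$K(b)\le\bar K\le K(x)$. Conformal covariance under $\phi$ gives
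$Q(b,x)=K(b)K(x)/\bar K^2$, so $K(x)\ge\bar K\ge K(b)/Q(b,x)$. Therefore
$\Psi_\omega\ge(x-b)^pK(b)^wQ(b,x)^{\lambda-w}$. By \eqref{holder} and scaling,
$$
F(b,x)\ge(x-b)^pf_\lambda(b)^{w/\lambda}f_\lambda(b/x)^{1-w/\lambda},
$$
and the claim follows from (i) and (ii).
\end{proof}

\noindent{\bf Proof of Theorem \ref{commute}.}
We find the decay rate of $F(\delta,2\delta)$ in two ways. Since $K$ is
increasing, $\Psi_\omega$ lies between $(x-b)^pK(b)^w$ and $(x-b)^pK(x)^w$. So
\begin{equation}\label{way1}
F(\delta,2\delta)=\delta^{\,p+\alpha(w)+o(1)}.
\end{equation}

Next, let $G=b^s(x-y)^q$, where $s,q\ge0$ and $y$ stands for either $a=0$ or
$b$. Its extension is $(b-a)^s(x-y)^q$ times a power of $z-a$. For $x\le1/2$,
\eqref{L} gives
\begin{equation}\label{LH}
\frac{\LL G}G=\frac{\Lambda(q)}{(x-y)^2}-\frac1{x^2}-\frac s{x(x-b)}
-\frac\lambda{(x-b)^2}+O(1/x).
\end{equation}
We apply Lemma~\ref{compare} with $X=\{x\le x_0\}$ and
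$Y=\{x_0/2\le x\le x_0\}$, where $x_0$ is small, depending on $s$ and $q$. By
\eqref{LH}, $\LL1<0$ on $X$. Also, $F\le Cf_\lambda(b)(x-b)^p$ on $X$, so $F$
vanishes at infinity there.

Suppose that $0<s<\alpha(\lambda)$ and $\Lambda(q)<1+\lambda+s$, and take $y=0$.
Since $x-b<x$, \eqref{LH} gives $\LL G<0$ on $X$. On $Y$, we have
$F\le Cf_\lambda(b)\le CG$. Hence $F\le CG$ on $X$.

Suppose instead that $s>\alpha(\lambda)$ and $\Lambda(q)>1+\lambda+s$, and take
$y=b$. Now $\LL G>0$ on $X$, and $G$ vanishes at infinity on $X$. Since $q>p$,
Lemma~\ref{hest}(iii) gives $F\ge cG$ on $Y$. Hence $F\ge cG$ on $X$.

Let $q_0:=S^*(p)$, so that $\Lambda(q_0)=1+\lambda+\alpha(\lambda)$. In both
cases we may let $(s,q)$ tend to $(\alpha(\lambda),q_0)$, and so
$F(\delta,2\delta)=\delta^{\,\alpha(\lambda)+q_0+o(1)}$. With \eqref{way1}, this
yields $\alpha(w)+p=\alpha(\lambda)+q_0$. Since $w=\lambda+p+5/8$, we conclude
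that
$$
S(w)=\Lambda(q_0)+q_0+5/8=\Lambda(q_0+3/4). \eqno\qed
$$

\section{The concavity argument}\label{sconc}

\begin{lemma}\label{rigid}
Let $\Phi:(0,\infty)\to(0,\infty)$ be concave and let $\ell>0$. If
$\Phi^*(p+\ell)=\Phi^*(p)+\ell$ for all $p>0$, then $\Phi^*(p)-p$ is constant.
\end{lemma}

\begin{proof}
The function $P(p):=\Phi^*(p)-p$ is continuous and $\ell$-periodic, and has a
right derivative everywhere. Taking right derivatives in
$\Phi(\Lambda(p))=\Lambda(p+P(p))$ gives
$$
\Phi'(\Lambda(p))=\frac{4p+4P(p)+1}{4p+1}\,\bigl(1+P'(p)\bigr).
$$
Replace $p$ by $p+n\ell$ and let $n\to\infty$. The right side tends to
$1+P'(p)$. Since $\Phi'$ is monotone, the limit of the left side does not depend
on $p$. So $P'$ is constant. Thus $P$ is affine and periodic, hence constant.
\end{proof}

\noindent{\bf Proof of Theorem \ref{half}.}
By \eqref{rect} and H\"older's inequality, $h\mapsto\tx(w',1,h)$ is concave for
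every $w'\ge0$. By \eqref{mass}, it is at least $1$. In particular, $S$ is
concave, and Theorem~\ref{commute} and Lemma~\ref{rigid} show that $S^*(p)-p$ is
constant. To find the constant, keep in \eqref{rect} only the crossings that
stay below height $(1-\eps)\pi$. Their mass is at least $ce^{-T/(1-\eps)}$, and
they have $L_+\le T/\eps$. Thus $1\le S(h)\le(1-\eps)^{-1}+h/\eps$, so
$S(0+)=1=\Lambda(1)$ and
\begin{equation}\label{S}
S^*(p)=p+1 .
\end{equation}

Now fix $q>0$ and let $\Phi(h):=\tx(\Lambda(q),1,h)$. By symmetry and
\eqref{cascade}, both $\Phi(S(h))$ and $S(\Phi(h))$ equal
$\tx(\Lambda(q),1,1,h)$. Hence Lemma~\ref{rigid} applies to $\Phi$ with
$\ell=1$, and
$$
\tx\bigl(\Lambda(q),1,\Lambda(p)\bigr)=\Lambda\bigl(p+\kappa(q)\bigr)
$$
for some function $\kappa$. The left side is symmetric in $p$ and $q$, so
$\kappa(q)-q$ is constant. This constant is $1$, because
$\tx(1,1,1)=S(S(1))=\Lambda(3)$. The left side also equals
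$S\bigl(\tx(\Lambda(q),\Lambda(p))\bigr)$, so \eqref{S} gives
$$
\tx\bigl(\Lambda(q),\Lambda(p)\bigr)=\Lambda(p+q).
$$
Deleting zero arguments and using \eqref{cascade} inductively, we obtain the
first identity in \eqref{goal}.
\qed

\medskip\noindent{\bf Remark.}
Identity \eqref{S} was already proved in \cite{LSW1}. For a reader who grants
that paper, Lemma~\ref{rigid} and the last paragraph above are a complete proof
of Theorem~\ref{half}.

\section{Plane exponents}\label{splane}

We now work in case (C), with $a=0$. Set $\theta_1:=x/2$ and
$\theta_2:=(x-b)/2$, so that $0<\theta_2<\theta_1<\pi$. By \eqref{S},
$\alpha(\lambda)=4p/3$. Define
$$
\nu(q):=\frac{(q+3/4)^2}3-\frac1{12}=\frac{q^2}3+\frac q2+\frac5{48}.
$$

\begin{theorem}\label{radial}
For all $p>0$, $\xi\bigl(1,\Lambda(p+3/4)\bigr)=\nu(p+1)$.
\end{theorem}

The next lemma gives the boundary behavior of $F$ and relates $F$ to $\xi(1,w)$.

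\begin{lemma}\label{cest}
Let $T_0>4$, $X:=\{T\ge T_0\}$ and $Y:=\{T_0\le T\le T_0+1\}$.
\begin{enumerate}
\item[(i)] $F$ vanishes at infinity on $X$, and $F\le C\sin^s(b/2)$ if
$0<s<4p/3$.
\item[(ii)] If $s>4p/3$ and $\eps>0$, then $F\ge c\,b^s$ on the part of $Y$
where $\sin\theta_1,\sin\theta_2\ge\eps$.
\item[(iii)] $\sup\{F(\omega):\im z=T\}=e^{-\xi(1,w)T+o(T)}$ as $T\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Lift $B$ to an excursion from $0$ in the strip $\{0<\im\zeta<T\}$, and
condition on its endpoint $v$. If $K\ne0$, the lift of $O$ adjacent to
$(0,2\pi)$ lies to the right of this excursion. Map the strip onto $\HH$,
sending $0,+\infty,v$ to $0,1,\infty$. A point $u\in(0,2\pi)$ goes to a point
below $1-e^{-\pi u/T}$, and the relevant lift of $z$ goes to a point of
$(1,\infty)$. The Poisson kernel between the two sides of the strip is bounded,
uniformly in $T>4$. So domain monotonicity and Lemma~\ref{hest} give
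$$
\int K(u)^h\,d\mu_\omega\le Cf_h(1-e^{-\pi u/T})\le Cu^s,\qquad 0<s<\alpha(h).
$$
By reflection, the bound $C(2\pi-u)^s$ holds too. Since $K$ is uniformly
bounded, taking $u=b$ gives $F\le C\sin^s(b/2)$, and taking $u=x$ bounds $F$ by
$C$ times a positive power of $\sin\theta_1$. Finally, $F\le C\theta_2^p/T$
directly from the definition. These bounds show that $F$ vanishes at infinity
on $X$.

(ii) Let $\Omega$ be the parallelogram with base $[-\eps/2,x+\eps/2]$ whose top
side is centered at a lift of $z$ with $|\re z|\le\pi$. It embeds in $\Cyl_T$.
Keep only the paths that stay in $\Omega$ and end at a point $v$ with
$z-v\in[\eps/4,\eps/2]$; their mass is at least $c$. Computing $K$ in
$\Omega\setminus B$ can only decrease $\Psi_\omega$. Now map $\Omega$ onto $\HH$,
sending $0,z,v$ to $0,1,\infty$. By compactness, the derivative of this map is
bounded above and below on $[0,x]$ and at $z$. The claim therefore follows from
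Lemma~\ref{hest}(iii).

(iii) Let $I(B)$ and $M(B)$ be the integral and the supremum of
$H_{\Cyl_T\setminus B}(u,z)$, as $u$ and $z$ run over the two circles. By
\eqref{mass}, \eqref{cyl} and rotation invariance,
\begin{equation}\label{I}
\int I^w\,d\mu_\omega=e^{-\xi(1,w)T+o(T)}.
\end{equation}
The same holds with $M$ in place of $I$. One inequality is clear, as
$I\le4\pi^2M$. For the other, stop a crossing $B$ when it first reaches height
$T-1$, and let $B^\circ$ be the part after the last visit to height $1$. This is
a crossing of a copy of $\Cyl_{T-2}$. By the last-exit decomposition, the image
of $\mu_{\Cyl_T}(u,v)$ under $B\mapsto B^\circ$ has a density with respect to the
crossing measure of that copy. The density is a constant times two Poisson
kernels, each evaluated at distance $1$ from the circle carrying its pole, so it
is bounded uniformly in $u$, $v$ and $T$. Applied to the excursions that avoid
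$B$, this gives $M(B)\le CI(B^\circ)$. Applied to $B$, it then bounds
$\int M^w\,d\mu_\omega$ by $C$ times the integral \eqref{I} for $T-2$.

Since $\Psi_\omega\le CM^w$, the upper bound in (iii) follows. For the lower
bound, it suffices by \eqref{holder} to show that, for every path with $M>0$,
\begin{equation}\label{thirds}
\iiint\Psi_\omega\,db\,dx\,|dz|\ge c\,I^nM^{w-n},\qquad n:=w+p+2 .
\end{equation}
Both sides are homogeneous of degree $w$ in the kernel, so assume that $M=1$.
The set of $(u,z)$ where the kernel exceeds $I/(8\pi^2)$ has area at least
$I/2$. Let $\ell(z)$ be the length of its section at $z$. If $b$ is in the first
third of this section (by measure) and $x$ in the last third, then
$\Psi_\omega\ge cI^w\ell(z)^p$. So the left side of \eqref{thirds} is at least
$cI^w\int\ell(z)^{p+2}\,|dz|$, which is at least $cI^n$ by Jensen's inequality.
\end{proof}

\noindent{\bf Proof of Theorem \ref{radial}.}
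Consider $G=e^{-\tau T}\sin^{q_1}\theta_1\,\sin^{q_2}\theta_2\,
\sin^s(\theta_1-\theta_2)$. Substituting in \eqref{L}, and using
$\cot(\theta_1-\theta_2)(\cot\theta_2-\cot\theta_1)
=1+\cot\theta_1\cot\theta_2$, we find
\begin{equation}\label{LC}
\begin{aligned}
\frac{4\LL G}G={}&\frac{\Lambda(q_1)-1}{\sin^2\theta_1}
+\frac{\Lambda(q_2)-\lambda}{\sin^2\theta_2}
+\Bigl(\frac43q_1q_2-s\Bigr)
\frac{\cos(\theta_1-\theta_2)}{\sin\theta_1\sin\theta_2}\\
&+2\bigl(\tau-\nu(q_1+q_2)\bigr)+O(e^{-T}).
\end{aligned}
\end{equation}
The error is uniform in the angles. Indeed, $\beta=-1/12+O(e^{-T})$ and
$V'(z-x)=O(e^{-T})$. On $\R$, the series in \eqref{V} is periodic, vanishes at
$0$ and has derivative $O(e^{-T})$, which cancels the poles of the cotangents in
$\partial_a\log G$ and $\partial_b\log G$.

Fix $t\ne1$ close to $1$, let $\sigma$ be the sign of $1-t$, and set
$$
s:=\tfrac43t^2p,\qquad \tau:=\nu(t+tp)+t-1>0 .
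$$
With these values, let $G_1$ and $G_0$ be the functions $G$ for
$(q_1,q_2)=(t,tp)$ and $(q_1,q_2)=(0,0)$. Take $X$ and $Y$ as in
Lemma~\ref{cest}, with $T_0$ large. By \eqref{LC}, $\LL1<0$ and
$\sigma\LL G_1\le-cG_1$ on $X$. Since $(4p/3)^2<4\lambda$, we have $s^2<4\lambda$,
and so
$$
\LL G_0/G_0\le C-c\,(\sin^{-2}\theta_1+\sin^{-2}\theta_2).
$$
Thus $\LL G_0<0$ unless both sines are bounded below, and in that case
$\LL G_0\le CG_1$. It follows that, for small $\eps>0$, the function
$\hat G:=G_1+\sigma\eps G_0$ satisfies $\sigma\LL\hat G<0$ on $X$.

If $t<1$, then $\hat G\ge\eps G_0$, so $F\le C\hat G$ on $Y$ by
Lemma~\ref{cest}(i). Since $F$ vanishes at infinity, Lemma~\ref{compare} gives
$F\le C\hat G\le Ce^{-\tau T}$ on $X$.

If $t>1$, then $\hat G\le0$ unless both sines are bounded below, so
$F\ge c\hat G$ on $Y$ by Lemma~\ref{cest}(ii). Since $\hat G\le G_1$ and $G_1$
vanishes at infinity, Lemma~\ref{compare} gives $F\ge c\hat G$ on $X$. For small
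$\eps$, this implies $F\ge ce^{-\tau T}$ at
$(\theta_1,\theta_2)=(2\pi/3,\pi/3)$.

Letting $t\to1$ from both sides and using Lemma~\ref{cest}(iii), we obtain
$\xi(1,w)=\nu(p+1)$.
\qed

\medskip\noindent{\bf Proof of Theorem \ref{plane}.}
Let $q\ge2$ and $p:=q-7/4$. Then $w=\Lambda(q-1)\ge1$, and
$\tx(1,w)=\Lambda(q)$ by \eqref{S}. By \eqref{xieta} and Theorem~\ref{radial},
$$
\eta(\Lambda(q))=\xi(1,w)=\nu(q-3/4)=\frac{q^2}3-\frac1{12}.
$$
Since $\Lambda(2)=10/3$, this is the formula for $\eta$. If $w_1,w_2\ge1$, then
$\tx(w_1,\dots,w_k)\ge10/3$ by Theorem~\ref{half}, and the formula for $\xi$
follows from \eqref{xieta}.
\qed

\begin{thebibliography}{99}

\bibitem{BPZ} A.~A. Belavin, A.~M. Polyakov, A.~B. Zamolodchikov (1984),
Infinite conformal symmetry in two-dimensional quantum field theory,
Nuclear Phys. B {\bf 241}, 333--380.

\bibitem{FW} R. Friedrich, W. Werner (2003),
Conformal restriction, highest-weight representations and SLE,
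Comm. Math. Phys. {\bf 243}, 105--122.

\bibitem{KS} M. Kuczma, A. Smajdor (1968),
Fractional iteration in the class of convex functions,
Bull. Acad. Polon. Sci. S\'er. Sci. Math. Astronom. Phys. {\bf 16}, 717--720.

\bibitem{L} G.~F. Lawler (2005),
{\em Conformally Invariant Processes in the Plane},
Amer. Math. Soc.

\bibitem{LSW1} G.~F. Lawler, O. Schramm, W. Werner (2001),
Values of Brownian intersection exponents I: Half-plane exponents,
Acta Math. {\bf 187}, 237--273.

\bibitem{LSW2} G.~F. Lawler, O. Schramm, W. Werner (2001),
Values of Brownian intersection exponents II: Plane exponents,
Acta Math. {\bf 187}, 275--308.

\bibitem{LSW3} G.~F. Lawler, O. Schramm, W. Werner (2002),
Values of Brownian intersection exponents III: Two-sided exponents,
Ann. Inst. H. Poincar\'e Probab. Statist. {\bf 38}, 109--123.

\bibitem{LSWup} G.~F. Lawler, O. Schramm, W. Werner (2002),
Sharp estimates for Brownian non-intersection probabilities,
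in {\em In and Out of Equilibrium}, Progr. Probab. {\bf 51}, 113--131.

\bibitem{LSWr} G.~F. Lawler, O. Schramm, W. Werner (2003),
Conformal restriction: the chordal case,
J. Amer. Math. Soc. {\bf 16}, 917--955.

\bibitem{LW1} G.~F. Lawler, W. Werner (1999),
Intersection exponents for planar Brownian motion,
Ann. Probab. {\bf 27}, 1601--1642.

\bibitem{LW2} G.~F. Lawler, W. Werner (2000),
Universality for conformally invariant intersection exponents,
J. Eur. Math. Soc. {\bf 2}, 291--328.

\bibitem{W1} W. Werner (2001),
Critical exponents, conformal invariance and planar Brownian motion,
in {\em European Congress of Mathematics (Barcelona, 2000)}, Birkh\"auser;
arXiv:math/0007042.

\bibitem{W2} W. Werner (2004),
Girsanov's transformation for SLE$(\kappa,\rho)$ processes, intersection
exponents and hiding exponents,
Ann. Fac. Sci. Toulouse Math. {\bf 13}, 121--147.

\bibitem{Wu} H. Wu (2015),
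Conformal restriction and Brownian motion,
Probab. Surv. {\bf 12}, 55--103.

\bibitem{Z} D. Zhan (2004),
Stochastic Loewner evolution in doubly connected domains,
Probab. Theory Related Fields {\bf 129}, 340--380.

\end{thebibliography}

\end{document}
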